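\documentclass[a4paper]{amsart}
\usepackage{mathrsfs,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\def\G{\Gamma}
\def\g{\gamma}
\def\e{\varepsilon}
\def\R{\mathbb R}
\def\H{\mathbb H}
\def\Z{\mathbb Z}
\def\E{\mathbb E}
\def\LL{\mathcal L}
\def\slz{\mathrm{SL}_2(\mathbb Z)}
\newcommand{\abs}[1]{\left\lvert #1\right\rvert}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}

\begin{document}
\title{Distribution of Angles in Thin Horocyclic Strips}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every congruence group and every base point we prove that the angles of
the lattice points in a strip $X<1/\Im z\le X+X^{1/2+\e}$ are
equidistributed, with a power saving. This is the range predicted by square
root cancellation, whereas spectral theory gives $X^{2/3+\e}$. We deduce an
error term $O(X^{2/3-\delta})$ for the sector count ordered from a cusp. The
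main tool is a bound for incomplete Kloosterman sums of length $c^{\e}$, on
average over the modulus $c$.
\end{abstract}

\maketitle

\section{Introduction}
Let $\G\subset\mathrm{SL}_2(\R)$ be a cofinite discrete group acting on the
upper halfplane $\H$, and let $w\in\H$. The \emph{hyperbolic lattice point
problem} asks for the number of $\g\in\G$ such that $\g w$ lies in a disc of
area about $X$ with a given centre $z_1$. After the contribution of the small
eigenvalues has been removed, Selberg and Good \cite{Good} obtained the error
term $O(X^{2/3})$, and one expects $O(X^{1/2+\e})$. Chatzakos, Cherubini,
Lester and Risager \cite{CCLR} recently saved a power of $\log X$ for pairs of
Heegner points of different discriminants. Chatzakos and Dimakis \cite{CD}
proved the expected bound for cocompact groups and almost all pairs of points.

Let $\varphi_{z_0,w}(\g)\in\R/\Z$ be the angle at $z_0$, divided by $2\pi$,
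from the upward vertical to the geodesic leading to $\g w$. Boca \cite{Boca}
and Risager and Truelsen \cite{RT} determined the distribution of these angles
when the points are ordered by their distance to $z_1$, with exponents $7/8$
and (for the first theorem of \cite{RT}, without small eigenvalues) $11/12$.

In this paper we place the centre $z_1$ at a cusp. Discs then become the
regions $\Im z\ge 1/X$, and the direction of $\g w$ as seen from the cusp is
recorded by $\Re\g w$. There is a second angle, namely the normalized angle at
$w$ from the vertical to the geodesic leading to $\g^{-1}\infty$. It equals
\begin{equation*}
 \vartheta_w(\g)=\pi^{-1}\arg(cw+d)\in\R/\Z,\qquad
 \g=\begin{pmatrix}a&b\\c&d\end{pmatrix}.
\end{equation*}
Good \cite{Good} proved that the real parts are equidistributed, again with the
exponent $2/3$ for each fixed Weyl sum. His theorem was applied by Risager and
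Rudnick \cite{RR}, and discrepancy bounds were given by Truelsen \cite{Tr} and
by Horesh and Nevo \cite{HN}. The exponent $2/3$ gives equidistribution in a
strip $X<1/\Im z\le X+H$ for $H\ge X^{2/3+\e}$. The conjectured error term
would give it for $H\ge X^{1/2+\e}$. We reach the latter range
unconditionally, for every $w$.

From now on $\G$ is a congruence subgroup of $\slz$ and
\begin{equation*}
 C_\G=\frac{6}{\pi[\slz:\G]}.
\end{equation*}
The points $w$ and $z_0$ lie in a fixed compact subset of $\H$. Implied
constants may depend on this set, on $\G$ and on $\e$.

\begin{theorem}\label{thm:strip}
For every $\e>0$ there is a $\delta=\delta(\e)>0$ with the following property.
If $X^{1/2+\e}\le H\le X$, and $I\subset\R$ and $I'\subset\R/\Z$ are intervals
with $\abs I\le1$, then
\begin{multline*}
 \#\{\g\in\G\mid X<1/\Im\g w\le X+H,\ \Re\g w\in I,\ \vartheta_w(\g)\in I'\}\\
 =C_\G\abs I\abs{I'}H+O(HX^{-\delta}).
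\end{multline*}
\end{theorem}

Combining this with spectral theory we pass the exponent $2/3$.

\begin{theorem}\label{thm:global}
There is an absolute constant $\delta_0>0$ such that for all intervals
$I\subset\R$ with $\abs I\le1$
\begin{equation*}
 \#\{\g\in\G\mid \Im\g w\ge 1/X,\ \Re\g w\in I\}=C_\G\abs IX+O(X^{2/3-\delta_0}).
\end{equation*}
\end{theorem}

Both results can be transferred to an arbitrary observer $z_0=x_0+iy_0$. For
an interval $I\subset(0,1)$ put
\begin{equation*}
 \mathscr N^I_\G(X,z_0,w)=\#\{\g\in\G\mid \Im\g w\ge1/X,\ \varphi_{z_0,w}(\g)\in I\}.
\end{equation*}
We must keep $I$ away from the vertical direction, where the count is infinite.

\begin{theorem}\label{thm:observer}
Let $I$ lie in a fixed compact subinterval of $(0,1)$, and write
$m(I)=\int_I\pi y_0\sin^{-2}(\pi t)\,dt$. Then
\begin{equation*}
 \mathscr N^I_\G(X,z_0,w)=C_\G\,m(I)X+O(X^{2/3-\delta_0}),
\end{equation*}
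and for $X^{1/2+\e}\le H\le X$
\begin{equation*}
 \mathscr N^I_\G(X+H,z_0,w)-\mathscr N^I_\G(X,z_0,w)=C_\G\,m(I)H+O(HX^{-\delta}).
\end{equation*}
\end{theorem}

The density here is the limit of $\pi y_1\rho_{z_0,iy_1}$ as $y_1\to\infty$,
where $\rho$ is the density of \cite[Theorem 3]{RT}.

The case $\G=\slz$, $w=i$ has two classical interpretations. First, the numbers
$\Re\g i$ modulo one are the fractions $\nu/n$ with $\nu^2+1\equiv0\pmod n$ and
$n=c^2+d^2$. For $n\ge2$ each fraction arises from four pairs $(c,d)$. Hence
\begin{equation*}
 \#\{(n,\nu)\mid X<n\le X+H,\ \nu^2+1\equiv0\ (\mathrm{mod}\ n),\ \nu/n\in I\}
 =\frac{3\abs I}{2\pi}H+O(HX^{-\delta})
\end{equation*}
for $X^{1/2+\e}\le H\le X$. The spectral treatments of these roots by
Bykovski\u\i\ \cite{By} and Hejhal \cite{He} have the exponent $2/3$. At such
special points one can also save a power of a logarithm by multiplicativity, as
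Hooley did \cite{Ho64}, but a general $w$ has no such structure. Second,
$\abs{\g i}$ is the ratio of the lengths of $(a,b)$ and $(c,d)$. Thus the
equidistribution theorem of \cite{RR} for the shortest solution of $ad-bc=1$
remains true when $(c,d)$ is confined to an annulus of radius $R$ and width
$R^\e$.

Theorem \ref{thm:strip} rests on the following estimate. We write
$e(x)=\exp(2\pi ix)$. In a fraction $\bar d/c$ the bar denotes the inverse
modulo the denominator.

\begin{theorem}\label{thm:kloosterman}
For every $\e>0$ there is a $\delta>0$ with the following property. Let
$M\ge1$, $d_0$ and $h$ be integers with $0<\abs h\le L^{3/4}$, let
$L^\e\le N\le L$, and let $f:[1,L]\to\R$ satisfy
\begin{equation*}
 \abs{f(c)}\le L^{1+\delta},\qquad \abs{f(c)-f(c')}\le L^\delta\abs{c-c'}.
\end{equation*}
Then
\begin{equation*}
 \sum_{1\le c\le L}\Biggl\lvert\sum_{\substack{f(c)<d\le f(c)+N\\
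 (d,c)=1,\ d\equiv d_0\ (\mathrm{mod}\ M)}}
 e\Bigl(\frac{h\bar d}{c}\Bigr)\Biggr\rvert\ll_{\e,M}L^{1-\delta}N.
\end{equation*}
\end{theorem}

In particular the inner sum has a power saving for almost all moduli, and even
for almost all prime moduli. Cancellation in such short sums is predicted by a
conjecture of Hooley \cite{Ho72}. Weil's bound gives it for $N>c^{1/2+\e}$. The
bounds for bilinear forms with Kloosterman fractions \cite{DFI,BC,Pa} apply to
long boxes, and give nothing in a box of side $L^\e$ at distance $L$ from both
axes.

The idea of the proof is that the modulus is not intrinsic. On a lattice line
$d=jc-q$, reciprocity turns $e(h\bar d/c)$ into $e(h\bar c/q)$. If $q$ has only
small prime factors, then the $q$-analogue of van der Corput's method
\cite{GR,HB} gives cancellation on very short pieces of the line. We show that
the lines with such $q$, as the slope $j$ varies, cover the region almost
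evenly. This use of a freely chosen set of moduli is inspired by Jutila's
circle method \cite{Ju}.

We remark that we do not obtain the conjectured error term, since our constants
$\delta$ are very small. Nor do we improve Selberg's exponent for discs with a
centre in $\H$. We use in an essential way that $\Im\g w$ depends only on the
bottom row of $\g$.

\section{Short Kloosterman sums along a curve}
In this section we prove Theorem \ref{thm:kloosterman}. We may assume that $L$
is large and that $\e\le1/5$. Cut each interval into pieces of length
$L^{\e/2}$. The incomplete pieces contribute $O(L^{1+\e/2})$. After renaming
$\e$ we are reduced to the case
\begin{equation*}
 N=L^\e,\qquad \e\le1/10,\qquad \abs f\le2L^{1+\delta},
\end{equation*}
provided that $\delta\le\e$.

Fix an integer $k\ge10/\e$ and put
\begin{equation*}
 P=L^{1/(k+1)},\qquad U=\lfloor P^4\rfloor,\qquad \LL=(\log L)^k .
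\end{equation*}
Note that $P^{10}\le N$. Let $\mathcal M$ be the set of products of $k$
distinct primes from $(P,2P]$, and define
\begin{equation*}
 \omega(q)=\lambda\,\#\{m\in\mathcal M\mid m\text{ divides }q\},\qquad
 \lambda^{-1}=\sum_{m\in\mathcal M}\frac1m .
\end{equation*}
Then $\lambda\asymp\LL$. An integer $1\le q\le L^2$ has $O(1)$ prime factors
exceeding $P$, so $\omega(q)\ll\LL$ for such $q$.

We first show that $\omega$ has mean one on most short progressions. The
argument is the familiar one which combines a pointwise bound for a short
Dirichlet polynomial with a mean value for a long one (compare \cite{MR}). Put
\begin{equation*}
 g(q)=\omega(q)-1,\qquad G_r(q)=\frac1U\sum_{t=1}^Ug(q+rt).
\end{equation*}

\begin{lemma}\label{lem:weight}
There is a $\kappa=\kappa(k)\in(0,1/10]$ such that for $1\le r\le P^{1/10}$ and
$L\le Y\le LP^{1/2}$
\begin{equation*}
 \sum_{Y\le q\le2Y}\abs{G_r(q)}\ll r^2YP^{-\kappa}\LL .
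\end{equation*}
\end{lemma}

\begin{proof}
Let $\eta=P^3/Y$. For a residue class $a$ modulo $r$ put
\begin{equation*}
 D_a(y)=\sum_{\substack{y<v\le ye^\eta\\ v\equiv a\ (\mathrm{mod}\ r)}}\omega(v)
 -\frac{y(e^\eta-1)}r .
\end{equation*}
Integrate $D_q(y)\,dy/y$ over $[q,q+rU]$. Apart from $O(P^3)$ values of $v$
near the endpoints, each $v\equiv q$ in this interval receives the weight
$\eta$, and each $v$ outside it the weight $0$. The exceptional $v$ have weight
at most $\eta$. Hence
\begin{equation*}
 G_r(q)=\frac1{\eta U}\int_q^{q+rU}D_q(y)\frac{dy}y+O(\LL/P),
\end{equation*}
and therefore
\begin{equation}\label{eq:GD}
 \sum_{Y\le q\le 2Y}\abs{G_r(q)}\ll\frac1{\eta Y}\sum_{a\bmod r}
 \int_Y^{3Y}\abs{D_a(y)}dy+\frac{Y\LL}P .
\end{equation}

Write $v=mn$ with $m\in\mathcal M$. Since $r<P$ we have $(m,r)=1$. Fix a class
$m\equiv u\pmod r$, so that $n\equiv a\bar u\pmod r$. Put $n_0=Y/(2P)^k$ and
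$n_1=4Y/P^k$. Let $\mu$ be the signed measure on $(n_0,n_1]$ which is the
counting measure on the class $a\bar u$ minus $dx/r$. For $Y\le y\le3Y$ the
function $D_a(y)$ is the sum over $u$ of the functions
\begin{equation*}
 D(y)=\lambda\sum_{m\in\mathcal M,\ m\equiv u}\mu\bigl((y/m,\,ye^\eta/m]\bigr),
\end{equation*}
which we define for all $y>0$. By Plancherel's theorem for the Mellin transform
\begin{equation}\label{eq:plancherel}
 \int_0^\infty\abs{D(y)}^2\frac{dy}y
 =\frac1{2\pi}\int_\R\abs{A(t)Z(t)}^2\abs{\frac{e^{i\eta t}-1}t}^2dt,
\end{equation}
where $A(t)=\lambda\sum_{m\equiv u}m^{-it}$ and $Z(t)=\int x^{-it}d\mu(x)$.

Trivially $Z(t)\ll n_0$. We claim that for some $\kappa=\kappa(k)>0$
\begin{equation}\label{eq:Z}
 Z(t)\ll n_0P^{-\kappa}\qquad(\abs t\le L^2).
\end{equation}
Note that $P\ll n_0\ll P^{3/2}$. If $\abs t\le P^{1/2}$, partial summation
gives $Z(t)\ll1+\abs t$, which suffices. If $\abs t>P^{1/2}$, the continuous
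part of $\mu$ contributes $O(n_0/\abs t)$. The discrete part is an exponential
sum of length $\asymp N_1=n_0/r\gg P^{9/10}$, whose phase has $s$-th derivative
of size $\Lambda=\abs tN_1^{-s}$. For $s\ge2$ van der Corput's estimate
\cite[Theorems 5.9, 5.11, 5.13]{Ti} bounds this sum by a constant times
\begin{equation*}
 N_1\Lambda^{1/(2^s-2)}+N_1^{1-2^{2-s}}\Lambda^{-1/(2^s-2)} .
\end{equation*}
Since $N_1^{1/4}\le\abs t\le N_1^{3k+3}$, we can choose $2\le s\le3k+5$ with
$N_1^{-7/4}\le\Lambda\le N_1^{-1/2}$. As $2^{2-s}>\frac74(2^s-2)^{-1}$, both
terms save a power of $N_1$. This proves (\ref{eq:Z}).

The mean value theorem for Dirichlet polynomials \cite[Theorem 9.1]{IK} gives
\begin{equation*}
 \int_{-T}^T\abs{A(t)}^2dt\ll(T+P^k)P^k\LL^2 .
\end{equation*}
The last factor in (\ref{eq:plancherel}) is at most $\min(\eta^2,4t^{-2})$.
Moreover $\eta^{-1}\le P^k$ and $n_0P^k\asymp Y$. Summing over dyadic ranges of
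$t$ we see that (\ref{eq:plancherel}) is
\begin{equation*}
 \ll\LL^2P^kn_0^2\bigl(\eta^2P^kP^{-2\kappa}+L^{-2}\bigr)
 \ll(\LL\,\eta YP^{-\kappa})^2,
\end{equation*}
where we have taken $\kappa\le1/10$. By Cauchy's inequality
$\int_Y^{3Y}\abs{D}dy\ll\LL\,\eta Y^2P^{-\kappa}$. There are at most $r^2$
pairs $(a,u)$, so the lemma follows from (\ref{eq:GD}).
\end{proof}

The next lemma is the $q$-analogue of van der Corput's method \cite{GR,HB}, in
a form in which only one prime factor of the modulus matters. For the link with
Gowers norms see also \cite{FKM}.

\begin{lemma}\label{lem:vdc}
Let $p\in(P,2P]$ be a prime not dividing $a$. For $1\le i\le l$ let
$F_i:\Z\to\mathbb C$ be bounded by $1$ and periodic with a period
$r_i\le2P^3$ not divisible by $p$. If the interval $\mathcal I$ contains at
most $N$ integers, then
\begin{equation*}
 \sum_{n\in\mathcal I,\ p\nmid n}e\Bigl(\frac{a\bar n}p\Bigr)F_1(n)\cdots F_l(n)
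 \ll_lNP^{-2^{-l-2}} .
\end{equation*}
\end{lemma}

\begin{proof}
Let $\E$ denote an average over $\Z/p\Z$. For a function $\Phi$ on $\Z/p\Z$ put
$\Delta_v\Phi(n)=\Phi(n+v)\overline{\Phi(n)}$. The Gowers norms are given by
$\norm\Phi_{U^1}=\abs{\E\Phi}$ and
$\norm\Phi_{U^{s+1}}^{2^{s+1}}=\E_v\norm{\Delta_v\Phi}_{U^s}^{2^s}$. We show by
induction on $l$ that for $\abs\Phi\le1$
\begin{equation}\label{eq:gowers}
 \sigma:=\frac1N\Bigl\lvert\sum_{n\in\mathcal I}\Phi(n)F_1(n)\cdots F_l(n)\Bigr\rvert
 \ll_l\norm\Phi_{U^{l+1}}+P^{-2^{-l}} .
\end{equation}
For $l=0$ this holds because $p/N\le1/P$. Let $l\ge1$ and
$W=\Phi F_1\cdots F_{l-1}$. Shifting $n$ by $r_lu$, where $0\le u<p$, leaves
$F_l$ unchanged and alters the sum by $O(r_lp)=O(N/P)$. We average over $u$ and
apply Cauchy's inequality to get
\begin{equation*}
 \sigma^2\ll\E_{u,u'}\frac1N\Bigl\lvert\sum_{n\in\mathcal I}
 W(n+r_lu)\overline{W(n+r_lu')}\Bigr\rvert+P^{-2} .
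\end{equation*}
The inner sum has the original shape, with $l-1$ periodic factors and with
$\Phi$ replaced by a translate of $\Delta_v\Phi$, $v=r_l(u-u')$. As $p\nmid r_l$,
this $v$ is uniformly distributed modulo $p$. The inductive hypothesis and
H\"older's inequality give
\begin{equation*}
 \sigma^2\ll\E_v\norm{\Delta_v\Phi}_{U^l}+P^{-2^{1-l}}
 \le\norm\Phi_{U^{l+1}}^2+P^{-2^{1-l}},
\end{equation*}
which is (\ref{eq:gowers}).

Now let $\Phi(n)=e(a\bar n/p)$ and $\Phi(0)=0$, and put $s=l+1$. Up to
$O_s(1/p)$, the quantity $\norm\Phi_{U^s}^{2^s}$ is the average over
$v_1,\dots,v_s$ and $n$ of $e(R(n)/p)$, with the poles omitted, where
\begin{equation*}
 R(n)=\pm a\sum_{S\subset\{1,\dots,s\}}(-1)^{\abs S}\Bigl(n+\sum_{i\in S}v_i\Bigr)^{-1} .
\end{equation*}
For all but a proportion $O_s(1/p)$ of the tuples, no nonempty subsum of the
$v_i$ vanishes. Then $R$ has a simple pole at $0$, and at most $2^s$ poles in
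all, each of them simple. For such $R$ Weil's theorem \cite{We,Bo} gives
$\sum_ne(R(n)/p)\ll_sp^{1/2}$. Hence $\norm\Phi_{U^s}\ll_sp^{-2^{-s-1}}$.
\end{proof}

We can now prove Theorem \ref{thm:kloosterman}. Put
\begin{equation*}
 \rho=\min(\kappa/4,\,2^{-2k-5}),\qquad J=\lfloor P^\rho\rfloor,\qquad
 \delta=\rho/(5k+5).
\end{equation*}
Then $\abs f\le J^{1/4}L$, and $f$ has Lipschitz constant at most $J^{1/4}$.
The moduli $c\le LJ^{-1/4}$ contribute $O(LNJ^{-1/4})$, which is acceptable.
Let
\begin{equation*}
 \mathcal R=\{(c,d)\in\Z^2\mid LJ^{-1/4}<c\le L,\ f(c)<d\le f(c)+N\}.
\end{equation*}
Let $V(c,d)=e(h\bar d/c)$ if $(c,d)=1$ and $d\equiv d_0\pmod M$, and
$V(c,d)=0$ otherwise. It suffices to show that for all $\abs{\alpha_c}\le1$
\begin{equation}\label{eq:goal}
 \sum_{(c,d)\in\mathcal R}\alpha_cV(c,d)\ll LN\LL J^{-1/2} .
\end{equation}

Let $J<j\le2J$. For $(c,d)\in\mathcal R$ the integer $q=jc-d$ satisfies
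$L\le q\le3JL$. The points of $\mathcal R$ with a given value of $q$ are those
for which $c$ lies in
\begin{equation*}
 \mathcal I_j(q)=\{c\mid LJ^{-1/4}<c\le L,\ q<jc-f(c)\le q+N\}.
\end{equation*}
The function $jc-f(c)$ increases with slope at least $2$. So $\mathcal I_j(q)$
is an interval containing at most $N$ integers.

\subsection*{The covering is nearly even}
Put
\begin{equation*}
 \Omega(c,d)=\frac1J\sum_{J<j\le2J}\omega(jc-d).
\end{equation*}
We claim that
\begin{equation}\label{eq:variance}
 \sum_{\mathcal R}\abs{\Omega-1}^2
 =\frac1{J^2}\sum_{j,j'}\sum_{\mathcal R}g(jc-d)\,g(j'c-d)\ll\frac{LN\LL^2}J .
\end{equation}
The terms $j=j'$ are trivially of this size. Let $j'=j+r$ with $1\le r<J$. The
sum over $\mathcal R$ equals
\begin{equation*}
 \sum_qg(q)\sum_{c\in\mathcal I_j(q)}g(q+rc)
 =\sum_qg(q)\Bigl(\sum_{c\in\mathcal I_j(q)}G_r(q+rc)+O(U\LL)\Bigr).
\end{equation*}
Here $q+rc=j'c-d$, and this number takes each value in $[L,3JL]$ at most $N$
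times on $\mathcal R$. By Lemma \ref{lem:weight} the last expression is
\begin{equation*}
 \ll N\LL\sum_{L\le q'\le3JL}\abs{G_r(q')}+JLU\LL^2
 \ll LN\LL^2\bigl(J^3P^{-\kappa}+JU/N\bigr).
\end{equation*}
Since $J^4\le P^\kappa$ and $J^2U\le N$, this proves (\ref{eq:variance}).

By Cauchy's inequality we may insert the weight $\Omega$ in (\ref{eq:goal}) at
a cost $O(LN\LL J^{-1/2})$. It therefore suffices to prove (\ref{eq:goal}) with
the weight $\omega(jc-d)$ inserted, for each fixed $j$.

\subsection*{Cancellation along the lines}
Let $d=jc-q$. Then $(c,d)=(c,q)$, and when this equals $1$ we have
\begin{equation*}
 \frac{\bar d}c\equiv-\frac{\bar q}c\equiv\frac{\bar c}q-\frac1{cq}\pmod 1 .
\end{equation*}
Hence $V(c,d)=V_q(c)+O(L^{-1/4})$, where $V_q(c)=e(h\bar c/q)$ if $(c,q)=1$ and
$jc-q\equiv d_0\pmod M$, and $V_q(c)=0$ otherwise. The error term is
negligible. We are left with
\begin{equation*}
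 S_j=\sum_c\alpha_c\sum_{q:\ c\in\mathcal I_j(q)}\omega(q)V_q(c).
\end{equation*}
Cauchy's inequality in $c$ gives
\begin{equation}\label{eq:cauchy}
 \abs{S_j}^2\le L\sum_{\abs{q-q'}\le N}\omega(q)\omega(q')
 \Bigl\lvert\sum_{c\in\mathcal I_j(q)\cap\mathcal I_j(q')}V_q(c)\overline{V_{q'}(c)}\Bigr\rvert .
\end{equation}
The terms $q=q'$ contribute $O(L^2N\LL^2)$.

Suppose that $q\ne q'$ and $\omega(q)\omega(q')\ne0$. Write $q=mn$ with
$m=p_1\cdots p_k\in\mathcal M$. Then $n\le3JP\le P^2$. So $q$ is a product of
$k+1$ pairwise coprime factors, each at most $2P^3$: the exact powers of
$p_1,\dots,p_k$ dividing $q$, and a divisor of $n$. The same holds for $q'$.
Furthermore
\begin{equation*}
 0<\abs{nh(q-q')M}\le MP^2L^{3/4}N<L/P=P^k<m .
\end{equation*}
As $m$ is squarefree, one of its prime factors $p$ does not divide
$nh(q-q')M$. Thus $p$ divides $q$ exactly once, and $p\nmid hq'M$.

By the Chinese remainder theorem, $V_q(c)\overline{V_{q'}(c)}$ is a product of
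the following functions of $c$. One factor is $e(a\bar c/p)$, supported on
$p\nmid c$, where $a\equiv h\,\overline{(q/p)}\not\equiv0\pmod p$. The other
factors of $q$ and $q'$ give $2k+1$ periodic functions, and the congruence
conditions give one function of period $M$. All of these are bounded by $1$,
and their periods are at most $2P^3$ and prime to $p$. By Lemma \ref{lem:vdc}
with $l=2k+2$, the inner sum in (\ref{eq:cauchy}) is
$O(NP^{-2^{-2k-4}})=O(NJ^{-2})$.

There are $O(JLN)$ pairs $(q,q')$. Hence $\abs{S_j}^2\ll L^2N^2\LL^2/J$. This
gives (\ref{eq:goal}) and completes the proof of Theorem
\ref{thm:kloosterman}.\qed

\section{Effective equidistribution in thin strips}\label{sec:strip}
Choose $M\ge3$ with $\G(M)\subset\G$, and split $\G$ into cosets $\G(M)\g_1$.
We have $\vartheta_w(\g\g_1)=\vartheta_{\g_1w}(\g)+\vartheta_w(\g_1)$. So on
replacing $w$ by $\g_1w$ and translating $I'$, we may assume in Theorems
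\ref{thm:strip} and \ref{thm:global} that $\G=\G(M)$.

The stabilizer $\G_\infty$ of $\infty$ is generated by $z\mapsto z+M$. The
cosets $\G_\infty\g$ correspond bijectively to their bottom rows, which form
the set
\begin{equation*}
 \mathcal P=\{(c,d)\in\Z^2\mid(c,d)=1,\ c\equiv0,\ d\equiv1\ (\mathrm{mod}\ M)\}.
\end{equation*}
Write $w=u+iv$. For $\g$ with bottom row $(c,d)$ put
\begin{equation*}
 Q(c,d)=\frac1{\Im\g w}=\frac{(d+cu)^2+c^2v^2}v,\qquad
 \xi(c,d)=\frac{\Re\g w}M\in\R/\Z .
\end{equation*}
For $\mathcal D\subset\R^2$ we consider the Weyl sums
\begin{equation*}
 W_h(\mathcal D)=\sum_{(c,d)\in\mathcal P\cap\mathcal D}e(h\xi(c,d)).
\end{equation*}

Let $\mathcal D$ be the set defined by $X_1<Q\le X_2$ and
$\pi^{-1}\arg(cw+d)\in I'$. It has area $\pi\abs{I'}(X_2-X_1)$, and its
boundary has length $O(X_2^{1/2})$. M\"obius inversion gives
\begin{equation}\label{eq:count}
 W_0(\mathcal D)=C_\G M\abs{I'}(X_2-X_1)+O(X_2^{1/2}\log X_2),
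\end{equation}
since $\mathcal P$ has density $M^{-2}\prod_{p\nmid M}(1-p^{-2})=C_\G M/\pi$.

\begin{lemma}\label{lem:annulus}
For every $\e>0$ there is a $\delta>0$ with the following property. Let
$X^{1/2+\e}\le H\le X$ and $0<\abs h\le X^{7/20}$. Suppose that
$\mathcal D\subset\{X<Q\le X+H\}$ meets every line $c=\mathrm{const}$ in $O(1)$
intervals. Then
\begin{equation*}
 W_h(\mathcal D)\ll HX^{-\delta} .
\end{equation*}
\end{lemma}

\begin{proof}
By cutting the annulus into thinner ones we may assume that $\e\le1/10$ and
$H\asymp X^{1/2+\e}$. The annulus contains $O(H)$ integer points. For large $X$
no point of $\mathcal P$ in it has $c=0$.

Since $M\mid b$ we have $ad\equiv1\pmod{Mc}$. From
$\g w=a/c-1/(c(cw+d))$ we get
\begin{equation*}
 e(h\xi(c,d))=e\Bigl(\frac{h\bar d}{Mc}\Bigr)+O(\abs hX^{-1/2}),
\end{equation*}
and the error terms contribute $O(HX^{-3/20})$. The substitution
$(c,d)\mapsto(-c,-d)$ preserves $Q$ and $\bar d/(Mc)$. So it is enough to treat
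$c>0$, with $d$ in one of the classes $\pm1$ modulo $M$.

Let $\delta_1\le1/10$ be admissible in Theorem \ref{thm:kloosterman} for the
parameter $\e/2$. Put $\beta=\delta_1/2$ and $c_1=(1-X^{-\beta})\sqrt{X/v}$.
The part of the annulus with $c>c_1$ lies in a sector of angle
$O(X^{-\beta/2})$. It therefore contains $O(HX^{-\beta/2}+X^{1/2})$ integer
points.

For $0<c\le c_1$ the section of the annulus consists of two intervals of length
$O(HX^{-1/2+\beta/2})$, adjacent to the points
\begin{equation*}
 f_\pm(c)=-cu\pm\sqrt{vX-c^2v^2}.
\end{equation*}
On $[0,c_1]$ we have $f_\pm\ll X^{1/2}$ and $f_\pm'\ll X^{\beta/2}$. Let
$N=X^{\e/2}$. Apart from $O(N)$ integers, the section of $\mathcal D$ is a
disjoint union of some of the intervals
\begin{equation*}
 \bigl(f_\pm(c)+iN,\ f_\pm(c)+(i+1)N\bigr],\qquad
 i\in\Z,\quad i\ll HX^{-1/2+\beta/2}/N .
\end{equation*}
For each sign and each $i$ we apply Theorem \ref{thm:kloosterman} to the moduli
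$Mc$, with $L=Mc_1\asymp X^{1/2}$. Its hypotheses hold for large $X$. The range
$c\le c_1$ thus contributes
\begin{equation*}
 \ll\frac{HX^{-1/2+\beta/2}}N\,L^{1-\delta_1}N+LN
 \ll H\bigl(X^{-\delta_1/4}+X^{-\e/2}\bigr).\qedhere
\end{equation*}
\end{proof}

The Erd\H os--Tur\'an inequality \cite{ET} states that for every interval
$I_1\subset\R/\Z$ and every $B\ge1$
\begin{equation}\label{eq:ET}
 \#\{(c,d)\in\mathcal P\cap\mathcal D\mid\xi(c,d)\in I_1\}-\abs{I_1}W_0(\mathcal D)
 \ll\frac{W_0(\mathcal D)}B+\sum_{1\le h\le B}\frac{\abs{W_h(\mathcal D)}}h .
\end{equation}
Take $I_1=I/M$ and $B=X^{7/20}$, and let $\mathcal D$ be the set in
(\ref{eq:count}) with $X_1=X$ and $X_2=X+H$. Then the first term on the left is
the counting function of Theorem \ref{thm:strip}. The argument of $cw+d$ is
monotone in $d$, so Lemma \ref{lem:annulus} applies to $\mathcal D$. Together
with (\ref{eq:count}) this proves Theorem \ref{thm:strip}.\qed

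\section{Proof of Theorem \ref{thm:global}}
We keep the notation of Section \ref{sec:strip}. The plan is to smooth the
cut-off, to treat the smooth sum by spectral theory, and to treat the
transition range by Lemma \ref{lem:annulus}. The spectral step is standard, but
we include it because we need it on average over $h$.

Let $X^{1/4}\le T\le X^{1/3}$. Choose a smooth function $\Psi$ which equals $1$
on $[2X^{1/2},X]$ and vanishes outside $[X^{1/2},X+X/T]$. We may arrange that
$\Psi^{(n)}\ll_nX^{-n/2}$ on the lower transition interval and
$\Psi^{(n)}\ll_n(T/X)^n$ on the upper one. Consider the Poincar\'e series
\begin{equation*}
 F_h(z)=\sum_{\g\in\G_\infty\backslash\G}\Psi(1/\Im\g z)\,e(h\Re\g z/M).
\end{equation*}

\begin{lemma}\label{lem:spectral}
We have
\begin{equation*}
 \sum_{1\le h\le X^{7/20}}\frac{\abs{F_h(w)}}h
 \ll\bigl(X^{1/2}T^{1/2}+X^{39/64}\bigr)(\log X)^2 .
\end{equation*}
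\end{lemma}

\begin{proof}
The function $F_h$ is smooth and compactly supported on $\G\backslash\H$, and
it is orthogonal to the constants. By \cite[Theorem 7.3]{Iw} it has a pointwise
expansion
\begin{equation*}
 F_h(w)=\int\langle F_h,\phi\rangle\,\phi(w)\,d\phi .
\end{equation*}
Here $\int d\phi$ stands for the sum over an orthonormal basis of Maass cusp
forms together with the integrals over the Eisenstein series, since $\G(M)$ has
no nonconstant residual spectrum. Write the eigenvalue of $\phi$ as $1/4+t^2$,
where $t=t_\phi$. By the theorem of Kim and Sarnak \cite{KS}, either $t$ is
real or $\abs t\le7/64$. Write the $h$-th Fourier term of $\phi$ as
\begin{equation*}
 \nu_\phi(h)\,e^{\pi\abs{\Re t}/2}\sqrt y\,K_{it}(2\pi\abs hy/M)\,e(hx/M).
\end{equation*}
Unfolding gives
$\langle F_h,\phi\rangle=M\overline{\nu_\phi(h)}\,\mathcal K_h(t)$, where
\begin{equation*}
 \mathcal K_h(t)=e^{\pi\abs{\Re t}/2}\int_0^\infty\Psi(1/y)K_{it}(2\pi hy/M)\,y^{-3/2}dy .
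\end{equation*}

For $\abs t\le2$ we use $\abs{K_{it}(x)}\le K_{7/64}(x)\ll x^{-7/64}$ and get
$\mathcal K_h(t)\ll X^{39/64}$. For $\abs t>2$ we insert
\begin{equation*}
 K_{it}(x)=\frac\pi{2i\sinh\pi t}\sum_\pm\mp\sum_{n\ge0}
 \frac{(x/2)^{2n\pm it}}{n!\,\Gamma(n+1\pm it)} .
\end{equation*}
We have $\abs{\Gamma(n+1\pm it)}\gg\abs t^{1/2}e^{-\pi\abs t/2}$. Integrating
by parts once or three times we find
\begin{equation*}
 \int_0^\infty\Psi(x)\,x^{-1/2-2n\mp it}dx\ll X^{1/2-n}\abs t^{-1}(1+\abs t/T)^{-2},
\end{equation*}
uniformly in $n$. Since $h^2\le X$, summation over $n$ gives
\begin{equation}\label{eq:K}
 \mathcal K_h(t)\ll X^{1/2}\abs t^{-3/2}(1+\abs t/T)^{-2}\qquad(\abs t>2).
\end{equation}

Let $\mathcal B_1$ be the part of the spectrum with $\abs t\le2$, and for
$\tau=2,4,8,\dots$ let $\mathcal B_\tau$ be the part with
$\tau<\abs t\le2\tau$. By \cite[Proposition 7.2]{Iw}
\begin{equation}\label{eq:weyl}
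 \int_{\mathcal B_\tau}\abs{\phi(z)}^2d\phi\ll\tau^2+\tau\,y^*(z),\qquad
 y^*(z)=\max_{\g\in\slz}\Im\g z .
\end{equation}
We deduce from this that for $B\ge1$
\begin{equation}\label{eq:coeff}
 \sum_{B\le h<2B}\int_{\mathcal B_\tau}\abs{\nu_\phi(h)}^2d\phi\ll B\tau^2\log2B .
\end{equation}
Indeed, only bottom rows with $c^2y\le1$ can give $\Im\g z\ge1$, so
\begin{equation*}
 \int_0^1y^*(x+iy)\,dx\ll1+y+\sum_{1\le c\le y^{-1/2}}\frac1c .
\end{equation*}
Let $M\tau/(60B)\le y\le M\tau/(30B)$. Integrating (\ref{eq:weyl}) over $x$ and
using Parseval's identity we obtain
\begin{equation*}
 \sum_{B\le h<2B}\int_{\mathcal B_\tau}\abs{\nu_\phi(h)}^2
 e^{\pi\abs{\Re t}}\,yK_{it}(2\pi hy/M)^2d\phi\ll\tau^2\log2B .
\end{equation*}
Now integrate against $dy/y$. The argument $x$ of the Bessel function runs over
a dyadic interval on which $\tau/10\le x\le\tau/2$. For large positive $t$ we
have in this range \cite[\S7.13.2]{EMOT}
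\begin{equation*}
 e^{\pi t/2}K_{it}(x)=\frac{\sqrt{2\pi}}{(t^2-x^2)^{1/4}}
 \Bigl(\sin\bigl(t\operatorname{arccosh}(t/x)-\sqrt{t^2-x^2}+\pi/4\bigr)+O(1/t)\Bigr).
\end{equation*}
Hence the integral of $e^{\pi\abs{\Re t}}K_{it}^2\,dy/y$ is $\gg1/\tau$. For
bounded $t$ the same lower bound holds by compactness. Since $y\asymp\tau/B$,
this proves (\ref{eq:coeff}).

By Cauchy's inequality, (\ref{eq:weyl}) and (\ref{eq:coeff}),
\begin{equation*}
 \sum_{1\le h\le X^{7/20}}\frac1h\int_{\mathcal B_\tau}\abs{\nu_\phi(h)\phi(w)}d\phi
 \ll\tau^2(\log X)^2 .
\end{equation*}
We multiply by the bounds for $\mathcal K_h(t)$ and sum over $\tau$ to obtain
the lemma.
\end{proof}

Let $\mathcal D=\{Q\le X\}$, and let $\delta_2\le1/10$ be admissible in Lemma
\ref{lem:annulus} for $\e=1/10$. There are $O(X^{1/2})$ integer points with
$Q\le2X^{1/2}$. In the upper transition range we use partial summation and
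Lemma \ref{lem:annulus} with $H=X/T$. For $1\le h\le X^{7/20}$ this gives
\begin{equation*}
 W_h(\mathcal D)-F_h(w)\ll X^{1/2}+\max_{X\le x\le X+X/T}\abs{W_h(\{X<Q\le x\})}
 \ll X^{1-\delta_2}/T .
\end{equation*}
By (\ref{eq:count}), (\ref{eq:ET}) with $B=X^{7/20}$, and Lemma
\ref{lem:spectral}, the error term in Theorem \ref{thm:global} is
\begin{equation*}
 \ll X^{13/20}+\bigl(X^{1-\delta_2}/T+X^{1/2}T^{1/2}+X^{39/64}\bigr)(\log X)^2 .
\end{equation*}
The choice $T=X^{1/3-\delta_2/2}$ proves the theorem with
$\delta_0=\min(\delta_2/5,1/60)$.\qed

\section{Proof of Theorem \ref{thm:observer}}
We measure angles counterclockwise. The ray from $z_0$ with normalized angle
$t\in(0,1)$ ends at the real point $x(t)=x_0-y_0\cot\pi t$. It is either
vertical or an arc of a Euclidean circle which has radius at least $y_0$ and is
orthogonal to $\R$. For $y<y_0$ it therefore has exactly one point of height
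$y$, and the real part of this point is $x(t)+O(y^2)$.

Let $I$ have endpoints $t_1\le t_2$. At height $y<y_0$ the sector determined by
$I$ is then an interval with endpoints $x(t_1)+O(y^2)$ and $x(t_2)+O(y^2)$.
Note that $x(t_2)-x(t_1)=m(I)\ll1$.

Below height $X^{-1/2}$ the sector is thus squeezed between two vertical strips
(the inner one possibly empty) of width $m(I)+O(1/X)$. We cut these into $O(1)$
strips of width at most one. Theorem \ref{thm:strip} with $I'=\R/\Z$ now gives
the second assertion.

The sector is bounded in the Euclidean sense, so by Theorem \ref{thm:global}
only $O(X^{1/2})$ elements $\g$ carry $w$ to a point of the sector of height at
least $X^{-1/2}$. The same bound holds for the two strips. Applying Theorem
\ref{thm:global} to the strips gives the first assertion.\qed

\end{document}
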